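# Exact Simulation for the $\Phi^4_3$ Measure and Other Super-Renormalizable Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an exact simulation algorithm with finite expected running time for the $\Phi^4_3$ measure on the torus, the steady-state law of a singular stochastic PDE in three space dimensions. For every value of the coupling, it returns any finite family of Fourier coefficients of the continuum field, with no lattice, cutoff or burn-in error. It also covers even polynomial interactions with fractional Laplacians throughout the super-renormalizable range. The target is singular with respect to the free field, so acceptance-rejection with that proposal is impossible. We construct an explicit supersolution of Polchinski's equation. It represents the target as a killed diffusion, indexed by frequency and conditioned to survive forever. Survival is then decided by a finite computation.

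## 1. Introduction

Consider the torus $\mathbb T=(\mathbb R/\mathbb Z)^d$, a space-time white noise $\mathcal W$, and the infinite-dimensional Itô diffusion
$$\partial_{\mathsf t}\Phi=-(1-\Delta)^s\Phi-P'(\Phi)+\sqrt2\,\mathcal W, \tag{1.1}$$
where $P$ is an even polynomial with leading term $\lambda z^p$. In the cases of interest $\Phi$ is a distribution, and the lower coefficients of $P$ must be renormalized. The steady-state law is therefore defined through a limit.

Fix a smooth function $\chi:\mathbb R^d\to[0,1]$, given by elementary formulas, which is radial and radially nonincreasing, equals $1$ for $|\xi|\le1/2$ and vanishes for $|\xi|\ge1$. For $N\geq1$ let $\mu_N$ be the law of the centered stationary Gaussian field with covariance
$$C_N(x)=\sum_{\xi\in\mathbb Z^d}\chi(\xi/N)\,(1+4\pi^2|\xi|^2)^{-s}e^{2\pi i\xi\cdot x},$$
and set
$$\nu_N(d\phi)\propto\exp\Big(-\int_{\mathbb T}\Big[\lambda\phi^p+\sum_{n=2,4,\dots,p-2}a_{n,N}\,\phi^n\Big]dx\Big)\mu_N(d\phi). \tag{1.2}$$
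The main example is $d=3$, $s=1$, $p=4$, with
$$a_{2,N}=r-6\lambda G_N(0)+48\lambda^2\int_{\mathbb T} G_N^3,\qquad G_N=C_N-1,\quad r\in\mathbb R. \tag{1.3}$$
The limit $\nu=\lim_N\nu_N$ is then the $\Phi^4_3$ measure [2, 13, 14]. See [16] for the meaning of (1.1) and [1] for invariance. Our target is defined by (1.2), and (1.1) serves only as motivation.

We show that, for every $\lambda>0$ and $r\in\mathbb R$, any finite family of Fourier coefficients of a field with law $\nu$ can be sampled exactly in finite expected time. The cost is polynomial in the highest frequency requested, and further coefficients of the same field can be generated later. More generally, we only need $s\le1$ and the super-renormalizability condition $(d-2s)(p-2)<4s$. In three dimensions this allows the quartic model with any $3/4<s\le1$. The precise statement is Theorem 3.

Exact simulation of diffusions began with the acceptance-rejection sampler of Beskos and Roberts [7], which uses Brownian proposals. Blanchet and Zhang [10] showed that exactness is possible for general elliptic multivariate diffusions, where no such proposal exists, although their algorithm has infinite expected running time. Blanchet, Jin and Liu [9] recently obtained finite expected cost for uniformly elliptic diffusions with bounded coefficients and for their bridges. The methods of [9, 10] rest on transition densities in a fixed finite dimension.

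Any sampler for $\nu_N$, exact or not, leaves a cutoff bias. The same is true of lattice Langevin dynamics, even though these mix uniformly in the lattice spacing [5]. To our knowledge, no exact sampler for $\Phi^4_3$ was known, even with infinite expected running time.

There are three obstacles.

1. The measure $\nu$ is singular with respect to the free field [3, 17], so there is no likelihood ratio to evaluate.
2. A field at cutoff $N$ has order $N^d$ coordinates. Randomized multilevel methods [21] therefore need corrections that decay faster than $N^{-d}$.
3. An exact algorithm must account for rare large values of the field at all frequencies, while almost never looking at high frequencies.

We treat the frequency cutoff as a time variable. The effective potential then solves Polchinski's equation [4, 20]. High-order perturbation theory gives an approximate solution, but only for fields that are not too large. Our main idea is to truncate the potential at a level that grows with the frequency. The growth of this level produces a positive term, which dominates all the errors caused by the truncation. The result is an explicit supersolution, valid for all fields, whose defect on typical fields is smaller than any prescribed power of the frequency. The defect serves as a killing rate, much as in [7].

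Several ingredients come from elsewhere. The inductive bounds of Section 3.1 are a randomized version of the flow-equation method [11, 20]. Approximate solutions of flow equations are used to construct fields in [12, 15, 19], and the distinction between small and large fields is classical [6, 14]. Deciding an event that involves all fine scales by a change of measure is in the spirit of [8]. We also use the Bernoulli factory of [18].

We prove the convergence of $\nu_N$ along the way, because we need it for this particular regularization. Existence of the measure is of course known for $\Phi^4_3$, and the fractional quartic model is constructed in [12]. The constants in our algorithm are very large, so the contribution is theoretical.

Section 2 builds the sampler from two conditions on an approximate potential. Section 3 verifies these conditions and identifies the law that is sampled. Section 4 discusses what remains open. Appendix A contains the kernel estimates, and Appendix B derives (1.3).

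## 2. Exact Simulation Given a Supersolution

The following assumption is in force throughout.

**Assumption 1.** We have $0<s\le1$ and $\lambda>0$, the integer $p\ge4$ is even, and $(d-2s)(p-2)<4s$.

Fix $\alpha>\max(d-2s,0)$ with $\alpha(p-2)<4s$, and put
$$b=\frac{2s+\alpha}{p},\qquad \eta=2b-\alpha=2s-(p-2)b,\qquad R=R_t=t^b .$$
Then $\eta>0$ and $0<b<1$. Perturbing $\alpha$ if necessary, we assume that none of $b/\eta,\dots,(p-1)b/\eta$ is an integer.

From now on $t\ge1$ is a frequency, and a dot denotes $t\,\partial_t$. Let $\mathcal H_t$ be the space of real trigonometric polynomials with frequencies $|\xi|<t$. It has dimension $O(t^d)$, and $\mathcal H_1$ consists of the constants. Let $(e_a)$ be the real Fourier basis, and let $c_a(t)$ be the eigenvalues of convolution with $C_t$. With independent Brownian motions $B_a$, put
$$X_t=\sum_aB_a(c_a(t))\,e_a .$$
This process has independent increments, and $X_t\in\mathcal H_t$ has law $\mu_t$. Its coefficients with $|\xi|\le t/2$ do not change after time $t$. Define
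$$L_tF=\tfrac12\sum_a\dot c_a(t)\,D^2F[e_a,e_a],\qquad \Gamma_t(F,F')=\tfrac12\sum_a\dot c_a(t)\,DF[e_a]\,DF'[e_a].$$
By Appendix A,
$$\|\dot C_t\|_1\le Ct^{-2s}=Ct^{-\eta}R^{2-p},\qquad \sum_a\dot c_a(t)=\dot C_t(0)\le Ct^{\alpha}=Ct^{-\eta}R^2. \tag{2.1}$$

As in [9], we compute with exact real numbers. Arithmetic, comparisons, elementary functions, integer parts, and uniform or Gaussian draws have unit cost. The letters $C,c$ denote positive constants that do not depend on the frequency, the field or the cutoff. The algorithm uses finitely many of them. Each is a bound that comes from the elementary estimates below, and any valid value may be used.

An *estimator* of a number is a random variable with that mean. To *simulate* a sub-probability measure is to return a point with that law, and to report killing with the remaining probability.

We use two tools. Suppose that $z$ has an estimator $\hat z\in[0,B]$. Generate a Poisson$(B)$ number of copies, and mark each with probability $\hat z/B$. No copy is marked with probability $e^{-z}$. We call this the *Poisson coin*. The second tool is the following.

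**Theorem 1** (Bernoulli factory [18]). *Let $a>1$ and $\epsilon'\in(0,1)$ be known. Given independent coins of unknown bias $x$ with $ax\le1-\epsilon'$, one can generate a coin of bias $ax$. This takes at most $9.5\,a/\epsilon'$ input coins on average, and $O(1)$ operations per input coin.*

Suppose now that we are given functionals $U_t$ on trigonometric polynomials and a continuous real function $\gamma_t$. For constants $\delta,M>0$ put $\delta_t=\delta t^{-M}$ and
$$\kappa_t=\dot U_t+L_tU_t-\Gamma_t(U_t,U_t)-\gamma_t+\delta_t. \tag{2.2}$$
In both conditions below, $\phi,f\in\mathcal H_t$, and every estimator can be generated at cost $O(t^d)$.

**Condition 1.** On each $\mathcal H_T$ the function $U$ is of class $C^{1,2}$ in $(t,\phi)$, and $U_t(0)=0$. Moreover:

- (a) $|DU_t(\phi)[f]|\le CR^{p-1}\|f\|_1$, and $DU_t(\phi)[f]$ has an estimator bounded by $CR^{p-1}\|f\|_\infty$;
- (b) $\dot U_t(\phi)-\gamma_t$ has an estimator with values in $[-CR^p,\,CR^p(1+\|\phi\|_\infty)]$.

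**Condition 2.**

- (a) $\kappa_t(\phi)\ge\delta_t/2$;
- (b) if $\|\phi\|_\infty\le R$, then $\kappa_t(\phi)$ has an estimator with values in $[0,2\delta_t]$;
- (c) in all cases $\kappa_t(\phi)$ has an estimator bounded by $Ct^dR^{2p}(1+\|\phi\|_\infty)$.

For $u\le t$ and $\phi\in\mathcal H_u$, define
$$Q_{u,t}(\phi,d\psi)=\exp\Big(U_u(\phi)-U_t(\psi)+\int_u^t(\gamma_w-\delta_w)\frac{dw}w\Big)\,\mathbb P(\phi+X_t-X_u\in d\psi).$$
These kernels satisfy the Chapman–Kolmogorov equations. Itô's formula gives
$$Q_{u,t}1(\phi)=1-\int_u^tQ_{u,w}\kappa_w(\phi)\,\frac{dw}{w}. \tag{2.3}$$
All terms are integrable, because $DU$ is bounded on finite time intervals and $U$ and $\kappa$ grow at most linearly.

Thus $Q$ describes a diffusion killed at rate $\kappa\geq0$. Its survival probability $S_u=\lim_{t\to\infty}Q_{u,t}1$ satisfies $S_u=Q_{u,t}S_t$. Put
$$\Pi_t(d\psi)=\int\mu_1(d\phi)\,e^{-U_1(\phi)}Q_{1,t}(\phi,d\psi),\qquad \Pi_t^*(d\psi)=S_t(\psi)\,\Pi_t(d\psi).$$
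The total mass $\mathcal Z$ of $\Pi^*_t$ does not depend on $t$. We call the times $1,2,4,\dots$ dyadic.

**Theorem 2.** *There is a number $q$, depending only on $d,s,p,\alpha$, with the following property. If Conditions 1 and 2 hold with $M\ge q+1$, then $\mathcal Z>0$, and for dyadic $T$ Algorithm 3 samples $\Pi^*_T/\mathcal Z$ at expected cost $O(T^{q+1})$.*

*Given such a sample and a dyadic $T'>T$, one can sample $\Pi^*_{T'}/\mathcal Z$ without changing the coefficients with $|\xi|\le T/2$. The expected cost, averaged over the first sample, is $O(T'^{\,q+1})$.*

### 2.1. Tilted Kernels

Let $\epsilon=\min(\eta/3,b/2)$. A *tilt for $t$* is a functional $\ell(\phi)=\theta\phi(x)$ with $x\in\mathbb T$ and $|\theta|\le t^{\epsilon-b}$. For a constant $A$ put $\Theta(w)=Aw^{-\epsilon}$ and
$$K^\ell_{u,w}(\phi,d\psi)=e^{\ell(\psi)-\ell(\phi)-\Theta(u)+\Theta(w)}\,Q_{u,w}(\phi,d\psi). \tag{2.4}$$

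**Lemma 1.** *If $A$ is large enough, then for every tilt $\ell$ for $t$ and all $1\le u\le w\le t$,*
$$K^\ell_{u,w}1\le\exp\big(-t^{-\epsilon}\log(w/u)\big).$$

*Proof.* The kernel $K^\ell$ is built like $Q$, with $U-\ell$ in place of $U$ and $\delta_w+\epsilon Aw^{-\epsilon}$ in place of $\delta_w$. So (2.3) holds for it with killing rate
$$\kappa_w+2\Gamma_w(U_w,\ell)-\Gamma_w(\ell,\ell)+\epsilon Aw^{-\epsilon}.$$
Since $|\theta|\le w^\epsilon/R_w$, Condition 1(a) and (2.1) give
$$|2\Gamma_w(U_w,\ell)|=|\theta\, DU_w[\dot C_w(\cdot-x)]|\le Cw^{\epsilon-\eta},\qquad \Gamma_w(\ell,\ell)\le Cw^{2\epsilon-\eta}.$$
Both are at most $Cw^{-\epsilon}$. For large $A$ the killing rate is therefore at least $t^{-\epsilon}$. ∎

We fix such an $A$. Since $|U_1(\phi)|\le C|\phi|$ on $\mathcal H_1$, Lemma 1 implies
$$\Pi_t[\cosh(\theta\phi(x))]\le C\qquad\text{for }|\theta|\le t^{\epsilon-b}. \tag{2.5}$$

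Let $\mathbb G_t$ be the uniform grid with $\lceil7dt\rceil$ points per axis, and let $[\phi]_t=\max_{\mathbb G_t}|\phi|$. For $\phi\in\mathcal H_t$ this number costs $O(t^{2d})$ operations. Bernstein's inequality $\|\nabla\phi\|_\infty\le2\pi t\|\phi\|_\infty$ gives $\|\phi\|_\infty\le2[\phi]_t$.

Put $\theta_t=t^{\epsilon/2-b}$, and call $\phi$ *quiet at $t$* if $2\theta_t[\phi]_t\le1$. A quiet field has $\|\phi\|_\infty\le1/\theta_t\le R$. Summing (2.5) over the grid gives $\Pi_t[\exp(t^{\epsilon-b}[\phi]_t)]\le Ct^d$. Hence
$$\Pi_t\big[(1+\|\phi\|_\infty)\,I(\phi\text{ is not quiet at }t)\big]\le Ct^{d+1}\exp(-t^{\epsilon/2}/4). \tag{2.6}$$

### 2.2. Sampling of the Kernels

**Lemma 2.** *There is $q\ge2d$, depending only on $d,s,p,\alpha$, such that the following holds. Let $u\le t$, let $\phi\in\mathcal H_u$, and let $\ell$ be a tilt for $t$. Then $\frac12K^\ell_{u,t}(\phi,\cdot)$ can be simulated at expected cost $O(t^q(1+\|\phi\|_\infty))$. If $t=2u$, the same is true of $K^\ell_{u,t}(\phi,\cdot)$.*

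*Proof.* Let $n=\max(2,\dim\mathcal H_t)$, $B=CR_t^p$ and $h_0=c/(Bn)^2\le\log2$, with $C$ large and $c$ small.

Consider first one step, from $(u,\phi)$ to $w=ue^h\le t$ with $h\le h_0$. Write $X_w-X_u$ as $\zeta=\sum_a\sigma_aZ_ae_a$, where $Z$ is standard normal in $\mathbb R^n$ and $\sigma_a^2\le Ch$. The density of $K^\ell_{u,w}(\phi,\cdot)$ with respect to the law of $\phi+\zeta$ is $e^{-I}$, where
$$I=\int_0^1D(U_w-\ell)(\phi+y\zeta)[\zeta]\,dy+\int_u^w\big(\dot U_z(\phi)-\gamma_z+\delta_z+\epsilon Az^{-\epsilon}\big)\frac{dz}z .$$
Drawing $y$ and $\log z$ uniformly, Condition 1 provides an estimator $\hat I$ with
$$-B\|\zeta\|_\infty-Bh\le\hat I\le B\|\zeta\|_\infty+Bh(1+\|\phi\|_\infty).$$
We have $\|\zeta\|_\infty\le C\sqrt{nh}\,|Z|$. For small $c$ this gives $Bh\le\frac12$ and $B\|\zeta\|_\infty\le|Z|/\sqrt n\le\frac12+|Z|^2/(2n)$. Therefore
$$0\le\hat I+1+\frac{|Z|^2}{2n}\le2+\frac{|Z|^2}n+[\phi]_t .$$

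An *attempt* draws $Z$ with independent $N(0,(1-1/n)^{-1})$ coordinates, and accepts $\phi+\zeta$ by a Poisson coin of bias $\exp(-I-1-|Z|^2/(2n))$. The accepted points have law $K^\ell_{u,w}(\phi,\cdot)/a_n$, where $a_n=e(1-1/n)^{-n/2}\in[e,2e]$. Once $[\phi]_t$ is known, an attempt has expected cost $O(t^d(1+\|\phi\|_\infty))$.

For $\varrho\in\{\frac12,1\}$, the following algorithm removes the factor $1/a_n$.

> **Algorithm 1: Simulation of one step $\varrho K^\ell_{u,w}(\phi,\cdot)$.**
>
> 1. Apply Theorem 1 with $a=\varrho a_n$, using the acceptance indicators of independent attempts as input.
> 2. If the result is $0$, report killing.
> 3. Otherwise make new attempts until one is accepted, and output its point.

Suppose that $h\ge h_0/2$ or $\varrho=\frac12$. By Lemma 1 we may take $\epsilon'=h_0t^{-\epsilon}/4$, so line 1 uses $O(t^\epsilon/h_0)$ attempts on average. Line 3 is reached with probability $\varrho K^\ell_{u,w}1$, and then uses $a_n/K^\ell_{u,w}1$ attempts on average. It therefore contributes $O(1)$ attempts.

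Now split $[u,t]$ into the least number of steps of equal logarithmic length $h\le h_0$. Put the factor $\frac12$, if present, in the first step. Either $h\ge h_0/2$, or there is a single step and $t<2u$, in which case the factor is present. So Algorithm 1 applies to every step.

There are at most $1+h_0^{-1}\log t$ steps. Each increases the expectation of $\|\phi\|_\infty$, taken on the event of no killing, by at most $a_n\mathbb E\|\zeta\|_\infty\le C$. By Wald's equation the total expected cost is $O(t^q(1+\|\phi\|_\infty))$. The exponent $q$ arises only from $n=O(t^d)$, $B=O(t^{bp})$ and $t^\epsilon$. ∎

The exponent $q$ does not depend on $M$. This is what will make the expected running time finite.

### 2.3. Sampling of the Survival Indicator

Let $\Lambda_t(\phi)\ge1$ be the average of $\cosh(\theta_t\phi(x))$ over $x\in\mathbb G_t$.

**Lemma 3.** *There is a constant $C_*$ such that, for all $\phi\in\mathcal H_t$,*
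$$\rho_t(\phi):=\frac{\kappa_t(\phi)}{C_*t^{-M}\Lambda_t(\phi)}\in[0,1].$$
*A coin of bias $\rho_t(\phi)$ can be generated at expected cost $O(t^{2d})$.*

*Proof.* If $[\phi]_t\le R/2$, use Condition 2(b) and $C_*\ge2\delta$.

Otherwise put $y=[\phi]_t/R>\frac12$. By Condition 2(c), $\kappa_t(\phi)$ has an estimator bounded by a known number $B\geq\delta_t$, which is at most a constant times a fixed power of $ty$. On the other hand $\Lambda_t(\phi)\ge ct^{-d}\exp(t^{\epsilon/2}y)$, which dominates every power of $ty$. So for large $C_*$,
$$\rho':=\frac B{C_*t^{-M}\Lambda_t(\phi)}\le\frac{\delta_t}B\le1 .$$
We flip a coin of bias $\rho'$ and, if it succeeds, a coin of bias $\kappa_t/B$.

To obtain the latter, note that the estimator yields a coin of bias $x=(1-\kappa_t/B)/2$. Condition 2(a) gives $2x\le1-\delta_t/(2B)$. Theorem 1 produces a coin of bias $2x$ from $O(B/\delta_t)$ estimators, and we negate it. The expected number of estimators used is $O(\rho'B/\delta_t)=O(1)$. ∎

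Choose $t_0\ge1$ with $(2C_*/M)\,t_0^{-M}e^{1+A}\le\frac12$.

> **Algorithm 2: Simulation of the survival indicator, for $u\ge t_0$ and $\phi$ quiet at $u$.**
>
> 1. Draw $t$ with density $Mu^Mt^{-M-1}$ on $[u,\infty)$. Draw $x$ uniformly from $\mathbb G_t$ and a fair sign, and put $\ell(\psi)=\pm\theta_t\psi(x)$.
> 2. Put $\omega=(2C_*/M)\,u^{-M}e^{\ell(\phi)+\Theta(u)-\Theta(t)}$. With probability $1-\omega$, output $1$.
> 3. Otherwise simulate $\psi$ from $\frac12K^\ell_{u,t}(\phi,\cdot)$. If killing occurs, output $1$.
> 4. Otherwise output $0$ with probability $\rho_t(\psi)$, and output $1$ with the remaining probability.

**Lemma 4.** *Let $M\ge q+1$. The output of Algorithm 2 equals $1$ with probability $S_u(\phi)$, and $S_u(\phi)\ge\frac12$. The expected cost is $O(u^{q+1})$.*

*Proof.* Since $\theta_t\le\theta_u$ and $\phi$ is quiet, $|\ell(\phi)|\le1$. Hence $\omega\le\frac12$, and the output is $0$ with probability at most $\frac12$.

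Given $t$, the average of $e^{\ell(\psi)}$ over $\ell$ is $\Lambda_t(\psi)$. By (2.4) and (2.3), the probability of output $0$ is
$$\int_u^\infty C_*t^{-M}\,Q_{u,t}[\Lambda_t\rho_t](\phi)\,\frac{dt}t=\int_u^\infty Q_{u,t}\kappa_t(\phi)\,\frac{dt}t=1-S_u(\phi).$$
The cost bound follows from Lemmas 2 and 3, because $\mathbb E\,t^q\le Mu^q$ and $\|\phi\|_\infty\le u$. ∎

### 2.4. The Complete Sampler

For a constant field $\phi$, Condition 1(a) gives an estimator of $U_1(\phi)$ bounded by $C|\phi|$, and $C|\phi|\le\phi^2/4+C^2$. So the Poisson coin applies in line 1 below.

> **Algorithm 3: Exact simulation of $\Pi_T^*/\mathcal Z$.**
>
> 1. Draw $\phi\sim N(0,2)$ and accept it with probability $\exp(-U_1(\phi)-\phi^2/4-C^2)$. Repeat until acceptance. Set $u=1$.
> 2. If $u=T$, record $\phi$. If $u\ge\max(T,t_0)$ and $\phi$ is quiet at $u$, go to line 4.
> 3. Simulate $K^0_{u,2u}(\phi,\cdot)$. If killing occurs, go to line 1. Otherwise replace $\phi$ by the result and $u$ by $2u$, and go to line 2.
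> 4. Flip a coin of bias $e^{-\Theta(u)}$ and run Algorithm 2. If both return $1$, output the recorded field. Otherwise go to line 1.

*Proof of Theorem 2.* The measure $\Pi_t$ has a positive density with respect to $\mu_t$. So quiet fields have positive mass, and Lemma 4 gives $\mathcal Z>0$.

Line 1 produces the normalization of $\Pi_1$ at expected cost $O(1)$. Call one pass through lines 2–4 a trial. In a trial, the factors involving $\Theta$ multiply to $e^{-\Theta(1)}$, whatever the stopping time is.

We iterate $S_u=Q_{u,2u}S_{2u}$ up to the stopping time. By (2.6), the mass that is alive and not stopped at time $u$ tends to zero. Lemma 4 then shows that the output of a trial has sub-probability law $e^{-\Theta(1)}\Pi_T^*/\Pi_1[1]$. Thus the final output has the required law, and the expected number of trials does not depend on $T$.

The law of the state at time $u$ in a trial is at most $C\Pi_u$, and $\Pi_u[1+\|\phi\|_\infty]\le Cu$ by (2.6). So the times up to $2\max(T,t_0)$ cost $O(T^{q+1})$. A later time is reached only from a field that is not quiet, and (2.6) bounds the cost of all later times by a constant.

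For the extension, start from the sample $\phi$ at $u=T$ and run lines 2–4 with $T'$ in place of $T$. After each failure, restart from $(T,\phi)$. The output has conditional law $Q_{T,T'}(\phi,d\psi)S_{T'}(\psi)/S_T(\phi)$, so its law is $\Pi^*_{T'}/\mathcal Z$. The coefficients with $|\xi|\le T/2$ are unchanged.

The expected number of trials is $e^{\Theta(T)}/S_T(\phi)$. When we average over $\Pi_T^*/\mathcal Z$, the factor $S_T$ cancels. What remains is the cost of one trial integrated against $\Pi_T$, which was bounded above. ∎

## 3. Exact Simulation for Polynomial Fields

The counterterms $a_{n,N}$ in (1.2) are fixed by renormalization conditions at zero momentum. They are given by the finite recursion of Section 3.1, and contain one free real parameter $r_n$ for each $n$. For $\Phi^4_3$ the recursion gives (1.3); see Appendix B. We can now state the main result.

**Theorem 3.** *Suppose that Assumption 1 holds, and let the parameters $r_n$ be arbitrary. Then $\nu_N$ converges weakly on $H^{-1}(\mathbb T)$ to a probability measure $\nu$.*

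*There is an algorithm which, given $T\ge1$, outputs the Fourier coefficients $(\hat\phi(\xi))_{|\xi|\le T}$ with exactly their joint law under $\nu$. Its expected running time is $O(T^{q+1})$, where $q$ depends only on $d,s,p,\alpha$.*

*For any given sequence $T_1<T_2<\cdots$, the outputs can be generated successively as coefficients of a single field with law $\nu$. The $i$-th output has expected cost $O(T_i^{q+1})$.*

Section 3.1 constructs a polynomial that nearly solves Polchinski's equation. Section 3.2 turns it into a potential satisfying Conditions 1 and 2. Section 3.3 identifies the sampled law with $\nu$. We work with a cutoff $N\le\infty$ and times $t\le N$, and all constants are uniform in $N$. The algorithm itself uses only $N=\infty$.

### 3.1. A Random Representation of the Perturbative Potential

Let $F$ be a homogeneous polynomial of degree $n$ on the trigonometric polynomials. We write $F\in\mathcal M_t(B)$ if one can generate, at cost $O(1)$, a random vector $(W,y_1,\dots,y_n)\in\mathbb R\times\mathbb T^n$ such that
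$$|W|\,(1+t\max_i|y_i|)^2\le B,\qquad F(\phi)=\mathbb E\Big[W\int_{\mathbb T}\prod_{i=1}^n\phi(x+y_i)\,dx\Big]\quad\text{for }\phi\in\mathcal H_{2t}.$$
Here $|y|$ is the distance to $0$ on the torus. Note that $\mathcal M_u(B)\subset\mathcal M_t(B)$ for $u\ge t$. Sums of functionals of equal degree are represented by choosing a term at random.

Let $h_t$ be the kernel with Fourier coefficients $\chi(\xi/(2t))$. Convolution with $h_t$ maps into $\mathcal H_{2t}$. For $\phi\in\mathcal H_t$ we have $h_t*\phi=\phi$ and $\dot h_t*\phi=0$. The next lemma is proved in Appendix A.

**Lemma 5.** *Let $F\in\mathcal M_t(B)$ and $F'\in\mathcal M_t(B')$ have degrees $n,n'\ge2$.*

- *(a) $L_tF\in\mathcal M_t(CBt^\alpha)$ and $\Gamma_t(F,F')\in\mathcal M_t(CBB't^{-2s})$.*
- *(b) For $1\le t'\le t$, the functional $F(\phi)-F(1)\int\phi^n$ belongs to $\mathcal M_{t'}(CB(t'/t)^2)$.*
- *(c) Each of the operators $f\mapsto h_t*f$ and $f\mapsto\dot h_t*f$ has the form $\mathbb E[Wf(\cdot-y)]$, where $|W|\le C$ and $(W,y)$ costs $O(1)$.*

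We define polynomials $V^k_t$ recursively, starting from $V_t^0(\phi)=\lambda\int\phi^p$. For $k\ge1$ put
$$\Sigma^k_t=-(L_tV^{k-1}_t)^\circ+\sum_{k_1+k_2=k-1}\Gamma_t(V_t^{k_1},V_t^{k_2}),$$
where $^\circ$ removes the constant term. A second superscript $n$ denotes the part of degree $n$. Only finitely many even $n\ge2$ occur for each $k$. Set
$$\beta_{k,n}=b(p-n)-\eta k .$$
For $k\ge1$ this number is nonzero, by the choice of $\alpha$.

If $\beta_{k,n}<0$, define
$$V_t^{k,n}=-\int_t^N\Sigma_u^{k,n}\,\frac{du}u. \tag{3.1}$$
If $\beta_{k,n}>0$, then $n\le p-2$ and $\beta_{k,n}<2s\le2$. Let $k_n$ be the largest $k$ with $\beta_{k,n}>0$. It is at least $1$, because $\beta_{1,n}\ge\alpha$. Define
$$V_t^{k,n}(\phi)=\Big(r_nI(k=k_n)+\int_1^t\Sigma^{k,n}_u(1)\frac{du}u\Big)\int\phi^n-\int_t^N\Big(\Sigma_u^{k,n}(\phi)-\Sigma_u^{k,n}(1)\int\phi^n\Big)\frac{du}u. \tag{3.2}$$
In both cases $\dot V_t^k=\Sigma_t^k$. For finite $N$, the counterterms in (1.2) are
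$$a_{n,N}=r_n+\sum_{k=1}^{k_n}\int_1^N\Sigma_u^{k,n}(1)\,\frac{du}u .$$

**Lemma 6.** *The polynomials $V_t^{k,n}$ and $\Sigma_t^{k,n}$ are well defined and belong to $\mathcal M_t(Ct^{\beta_{k,n}})$. On $\mathcal H_{2t}$ they converge, as $N\to\infty$, to those defined with $N=\infty$.*

*Proof.* We use induction on $k$, the case $k=0$ being immediate. The definitions of $b$ and $\eta$ give
$$\beta_{k-1,n+2}+\alpha=\beta_{k,n},\qquad \beta_{k_1,n_1}+\beta_{k_2,n_2}-2s=\beta_{k_1+k_2+1,\,n_1+n_2-2}.$$
So the claim for $\Sigma^{k,n}$ follows from Lemma 5(a).

Write $\beta=\beta_{k,n}$. In (3.1), draw $u$ from the density proportional to $u^{\beta-1}$ on $[t,\infty)$. Use the representation of $\Sigma_u^{k,n}$ divided by $u$ times this density, with weight zero if $u>N$. This gives the bound $Ct^\beta$.

In the first integral of (3.2), use the density proportional to $u^{\beta-1}$ on $[1,t]$. By Lemma 5(b), the second integrand lies in $\mathcal M_t(Ct^2u^{\beta-2})$. There we use the density proportional to $u^{\beta-3}$ on $[t,\infty)$. Both parts have the bound $Ct^\beta$.

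Every trigonometric polynomial lies in $\mathcal H_{2u}$ for large $u$. So the integrals converge on all such polynomials and are continuously differentiable in $t$. Finally, pointwise convergence of polynomials of bounded degree on a finite-dimensional space implies convergence of their derivatives. Convergence as $N\to\infty$ thus follows by induction and dominated convergence. ∎

Fix $m\ge\max_nk_n$ so large that
$$M:=\eta(m+1)-bp\ge q+1 .$$
Put $V_t=\sum_{k=0}^mV_t^k$, $Y_t=V_t-V_t^0$ and $\gamma_t=L_tV_t(0)$. For finite $N$, the polynomial $V_N$ is exactly the integral in (1.2). The recursion gives
$$\dot V_t+L_tV_t-\Gamma_t(V_t,V_t)=\gamma_t+E_t, \tag{3.3}$$
where
$$E_t=(L_tV^m_t)^\circ-\sum_{\substack{k_1,k_2\le m\\ k_1+k_2\ge m}}\Gamma_t(V_t^{k_1},V_t^{k_2}).$$

Note that $t^{\beta_{k,n}}R^n=R^pt^{-\eta k}$. Let $\psi,f_1,f_2\in\mathcal H_{2t}$ with $\|\psi\|_\infty\le CR$. Lemmas 5 and 6 show that $\gamma_t$ has an estimator bounded by $CR^p$, and that
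$$E_t(\psi)\text{ has an estimator bounded by }CR^pt^{-\eta(m+1)}=Ct^{-M}. \tag{3.4}$$
Bounding one factor of each product in $L^1$ and the others in $L^\infty$, we also get
$$|DY_t(\psi)[f_1]|\le CR^{p-1}t^{-\eta}\|f_1\|_1,\qquad |D^2Y_t(\psi)[f_1,f_2]|\le CR^{p-2}t^{-\eta}\|f_1\|_1\|f_2\|_\infty. \tag{3.5}$$

### 3.2. Construction of the Supersolution

Let $j=3m+1$ and $g(z)=\min(1,(|z|-1)_+)$. Define piecewise polynomial functions
$$\tau(z)=\int_0^z(1-g^j)^2,\qquad v(z)=p\int_0^z\tau^{p-1},\qquad \Psi(z)=p\,v(z)-z\,v'(z).$$
On $[-1,1]$ we have $\tau(z)=z$, $v(z)=z^p$ and $\Psi=0$. The function $\tau$ is odd, of class $C^2$, concave on $[0,\infty)$ and constant on $[2,\infty)$. Also $g^j\le1-\tau'\le2g^j$. Consequently $\tau$, $\tau'$, $\tau''$ and $\tau-z\tau'$ are bounded, and
$$|z-\tau|+|\tau-z\tau'|+|1-\tau'|+|\tau''|\le Cg^{j-1}|z|. \tag{3.6}$$

For $z\ge1$, concavity gives $\tau-z\tau'\ge1-\tau'\ge g^j$. Hence
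$$\Psi'=p(p-1)\tau^{p-2}(\tau-z\tau')\ge g^j .$$
Similarly, $(z^p-v)'\ge pz^{p-2}(z-\tau)\ge cg^{j+1}z^{p-1}$. Integrating, and using symmetry, we obtain for all $z$
$$c\,g^{j+1}|z|\le\Psi(z)\le C|z|,\qquad z^p-v(z)\ge c\,g^{j+2}z^p. \tag{3.7}$$

Given a field $\phi$, write
$$\bar\phi=\phi/R,\qquad \tilde\phi=R\,\tau(\bar\phi),\qquad \psi=h_t*\tilde\phi,$$
and define
$$U_t(\phi)=\lambda R^p\int v(\bar\phi)+Y_t(\psi). \tag{3.8}$$
For every $\phi$ we have $\psi\in\mathcal H_{2t}$ and $\|\psi\|_\infty\le CR$. So (3.4) and (3.5) apply however large $\phi$ is.

**Proposition 1.** *If $\delta$ is large enough, then $U$ and $\gamma$ satisfy Conditions 1 and 2.*

*Proof.* The required regularity holds because $\tau$ and $v$ are of class $C^2$, and clearly $U_t(0)=0$.

Fix $\phi\in\mathcal H_t$. By (3.5) there is a function $J$ with $\|J\|_\infty\le CR^{p-1}$ and $\int Jf=DY_t(\psi)[h_t*f]$ for all $f$. Differentiating (3.8) gives
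$$\dot U_t(\phi)=\lambda bR^p\int\Psi(\bar\phi)+\dot V_t(\psi)+DY_t(\psi)[\dot\psi], \tag{3.9}$$
$$DU_t(\phi)[f]=\int\big(\lambda p\,\tilde\phi^{p-1}+\tau'(\bar\phi)J\big)f, \tag{3.10}$$
$$D^2U_t(\phi)[f,f]=\lambda p(p-1)\int\tau'(\bar\phi)\tilde\phi^{p-2}f^2+D^2Y_t(\psi)[f^*,f^*]+\frac1R\int J\,\tau''(\bar\phi)f^2. \tag{3.11}$$
Here $f^*=h_t*(\tau'(\bar\phi)f)$ and
$$\dot\psi=\dot h_t*\tilde\phi+bR\,h_t*\big(\tau(\bar\phi)-\bar\phi\,\tau'(\bar\phi)\big).$$

• **Estimators.** Each term in (3.9)–(3.11) is one of two kinds. It is either the integral of an explicit function, or a multilinear expression coming from $Y_t$ or $\dot Y_t$. In the second case the arguments are convolutions of explicit functions with $h_t$ or $\dot h_t$. Each explicit function can be evaluated at a point in $O(t^d)$ operations.

Draw the integration variable uniformly, use the representations of Lemma 6, and replace each convolution by an independent estimator from Lemma 5(c). Since $0\le\Psi(z)\le C|z|$, this gives the estimators in Condition 1. The $L^1$ bound in Condition 1(a) is read off from (3.10).

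The same procedure estimates $D^2U_t(\phi)[e_a,e_a]$ with bound $CR^{p-2}$. Choosing $e_a\in\mathcal H_t$ at random in $L_t$ and $\Gamma_t$, with independent estimators for the two factors of $\Gamma_t$, gives Condition 2(c).

• **Comparison with the polynomial.** Put
$$\mathcal D=\min\Big(1,\int g(\bar\phi)^{j-1}|\bar\phi|\Big).$$
Since $\phi\in\mathcal H_t$, we have $\psi-\phi=h_t*(\tilde\phi-\phi)$ and $\dot h_t*\tilde\phi=\dot h_t*(\tilde\phi-\phi)$. By (3.6) and the uniform bounds,
$$R^{-1}\|\psi-\tilde\phi\|_1+R^{-1}\|\dot\psi\|_1+\|1-\tau'(\bar\phi)\|_1+\|\tau''(\bar\phi)\|_1\le C\mathcal D. \tag{3.12}$$
We compare the three terms of Polchinski's equation in turn.

First, by (3.5) and (3.12), the last term of (3.9) is $O(R^pt^{-\eta}\mathcal D)$.

Second, for $f\in\mathcal H_t$ we have $DV_t(\psi)[f]=\int(\lambda p\psi^{p-1}+J)f$. This gradient and the one in (3.10) are both bounded by $CR^{p-1}$. They differ by at most $CR^{p-1}\mathcal D$ in $L^1$. By (2.1),
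$$|\Gamma_t(U_t,U_t)(\phi)-\Gamma_t(V_t,V_t)(\psi)|\le C\|\dot C_t\|_1R^{2p-2}\mathcal D\le CR^pt^{-\eta}\mathcal D .$$

Third, take $f=e_a\in\mathcal H_t$. Then $\|f\|_\infty\le\sqrt2$, and
$$\|f^*-f\|_1=\|h_t*((\tau'(\bar\phi)-1)f)\|_1\le C\mathcal D .$$
By (3.5) and (3.12), the expression (3.11) differs from $D^2V_t(\psi)[f,f]$ by at most $CR^{p-2}\mathcal D$. By (2.1),
$$|L_tU_t(\phi)-L_tV_t(\psi)|\le CR^pt^{-\eta}\mathcal D .$$

Combining these three estimates with (3.3) yields
$$\kappa_t(\phi)=\delta_t+E_t(\psi)+\lambda bR^p\int\Psi(\bar\phi)+O(R^pt^{-\eta}\mathcal D). \tag{3.13}$$
If $\|\phi\|_\infty\le R$, then $\psi=\phi$ and the last two terms vanish. So Condition 2(b) follows from (3.4) for large $\delta$.

• **Positivity.** For large $t$ and all $z$, we claim that
$$Ct^{-\eta}g^{j-1}|z|\le\lambda b\,\Psi(z)+C't^{-\eta(j+1)/2}.$$
If $g(z)^2\ge C''t^{-\eta}$ for a suitable constant $C''$, the first term on the right suffices, by (3.7). Otherwise $g(z)<1$, so $|z|\le2$ and the second term suffices.

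Since $(j+1)/2\ge m+1$, the sum of the last two terms of (3.13) is at least $-CR^pt^{-\eta(m+1)}=-Ct^{-M}$. For bounded $t$ the same bound holds with a larger constant, because $\Psi\ge0$ and $\mathcal D\le1$. Together with (3.4), this gives Condition 2(a) for large $\delta$. ∎

We also need to compare $U$ with the original potential at the cutoff.

**Lemma 7.** *For large finite $N$ and all $\phi\in\mathcal H_N$, we have $V_N(\phi)-U_N(\phi)\ge-C$. The difference is zero if $\|\phi\|_\infty\le R_N$.*

*Proof.* The second statement is clear. For the first, recall that $Y_N(\phi)=\sum_na_{n,N}\int\phi^n$. Here $|a_{n,N}|\le CR^{p-n}N^{-\eta}$, with $R=R_N$. Passing from $\phi$ to $\tilde\phi$ and then to $\psi$, we get from (3.6) and (3.12)
$$|Y_N(\phi)-Y_N(\psi)|\le CR^pN^{-\eta}\int g(\bar\phi)^{j-1}\bar\phi^p .$$
By (3.7),
$$V_N(\phi)-U_N(\phi)\ge R^p\int\big(c\,g(\bar\phi)^{j+2}-CN^{-\eta}g(\bar\phi)^{j-1}\big)\bar\phi^p .$$
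The integrand is negative only where $g(\bar\phi)^3<C'N^{-\eta}$, and there $|\bar\phi|\le2$. So the right side is at least $-CR^pN^{-\eta(j+2)/3}=-CN^{-M}$. ∎

### 3.3. Removal of the Cutoff

*Proof of Theorem 3.* We now mark the objects with finite cutoff by a superscript $N$. By Proposition 1, the estimates of Section 2 hold on $[1,N]$ uniformly in $N$. For $T\le N$ put
$$\Pi^{*,N}_T(d\phi)=\Pi_T^N(d\phi)\;Q^N_{T,N}\big[e^{U_N^N-V_N^N}\big](\phi).$$
By the definition of $Q$, this measure is proportional to the law of $X_T$ under the weight $\exp(-V_N^N(X_N))$. Under that weight, $X_N$ has law $\nu_N$. So the normalization of $\Pi_T^{*,N}$ and the measure $\nu_N$ give the same joint law to the coefficients with $|\xi|\le T/2$.

Lemma 3 and (2.5) give $\Pi_t^N[\kappa_t^N]\le Ct^{-M}$. For $T\le u\le N$, equation (2.3), Lemma 7 and (2.6) then imply
$$\big\|\Pi_T^{*,N}-(Q^N_{T,u}1)\,\Pi_T^N\big\|_{TV}\le\int_u^N\Pi^N_t[\kappa^N_t]\,\frac{dt}t+C\,\Pi_N^N(\|\phi\|_\infty>R_N)\le Cu^{-M}.$$
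The same bound holds for $N=\infty$, with $\Pi_T^*$ in place of $\Pi_T^{*,N}$.

For fixed $u$, the measure $(Q^N_{T,u}1)\,\Pi^N_T$ is the law of $X_T$ under the weight
$$\exp\Big(-U_u^N(X_u)+\int_1^u(\gamma^N_w-\delta_w)\frac{dw}w\Big).$$
By Lemma 6 this weight converges pointwise as $N\to\infty$. It is dominated by $\exp(C'+C'\|X_u\|_\infty)$, where $C'$ depends on $u$ but not on $N$. Letting $N\to\infty$ and then $u\to\infty$, we obtain
$$\Pi_T^{*,N}\to\Pi_T^*\quad\text{in total variation.}$$
The limit has mass $\mathcal Z>0$. Hence every finite family of Fourier coefficients converges in law under $\nu_N$.

Lemma 7 gives $\Pi_T^{*,N}\le C\Pi_T^N$, and (2.5) gives $\Pi^N_T[\|\phi\|_2^2]\le CT^{2b}$. So for large $N$ and $T\le N$,
$$\int\sum_{|\xi|\le T/2}|\hat\phi(\xi)|^2\,d\nu_N\le CT^{2b},\qquad \int\|\phi\|_2^2\,d\nu_N\le CN^{2b}.$$
Therefore $\nu_N$ has a uniformly bounded second moment in $H^{-b'}$ for any $b'\in(b,1)$. It is thus tight in $H^{-1}$, and converges to a limit $\nu$.

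For each $T$, the coefficients with $|\xi|\le T/2$ have the same law under $\nu$ as under $\Pi_T^*/\mathcal Z$. It remains to apply Theorem 2 at the least dyadic time that is at least twice the requested frequency. ∎

## 4. Conclusion

We have shown that the $\Phi^4_3$ measure, and the other fields covered by Assumption 1, can be sampled exactly in finite expected time. Neither renormalization nor singularity with respect to the free field prevents this. The method needs a supersolution whose defect decays faster than the cost of simulating one scale grows, and truncated perturbation theory supplies one. Three problems remain.

• **Problem 1:** The exponent $q$ and the order $m$ are large, and the constants grow rapidly with $m$ and $\lambda$. A practical algorithm would need a much cheaper version of Lemma 2.

• **Problem 2:** We work on a fixed torus and reject globally. We obtain no polynomial bound in the volume, and no sampler in infinite volume.

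• **Problem 3:** We sample the steady-state law of (1.1). Exact simulation of its transition law from a given initial condition is not addressed here.

## Appendix A. Kernel Estimates

**Lemma 8.** *Let $\sigma$ be a smooth function on $\mathbb R^d$ that can be evaluated at cost $O(1)$ and is supported in $|\xi|\le4t$. Suppose that $\sigma(-\xi)=\overline{\sigma(\xi)}$, and that its derivatives of order $i$ are bounded by $Bt^{-i}$ for $0\le i\le2d+2$. Put $k(y)=\sum_\xi\sigma(\xi)e^{2\pi i\xi\cdot y}$. Then, at cost $O(1)$, one can generate:*

- *(a) an estimator of $k(y)$ bounded by $CBt^d$, for any given $y$;*
- *(b) a pair $(W,y)$ with $|W|(1+t|y|)^2\le CB$ and $k*f=\mathbb E[Wf(\cdot-y)]$ for all bounded $f$.*

*Proof.* Let $\Delta_{\mathbb Z}$ be the lattice Laplacian. Summation by parts gives
$$k(y)=\Big(1+4t^2\sum_{i=1}^d\sin^2\pi y_i\Big)^{-d-1}\sum_\xi\big[(1-t^2\Delta_{\mathbb Z})^{d+1}\sigma\big](\xi)\,e^{2\pi i\xi\cdot y}.$$
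The terms of the sum are $O(B)$, and they vanish outside a box containing $O(t^d)$ points. Choose $\xi$ uniformly in that box and take the real part. This gives an estimator of $k(y)$ bounded by $CBt^d(1+t|y|)^{-2d-2}$, which proves (a).

For (b), draw the coordinates of $y$ independently from the density proportional to $(1+t|z|)^{-2}$ on $[-\frac12,\frac12]$. The joint density is at least $ct^d(1+t|y|)^{-2d}$. Let $W$ be the estimator divided by this joint density. ∎

The symbol of $\dot C_t$ is supported in $t/2\le|\xi|\le t$, so Lemma 8 applies with $B=Ct^{-2s}$. Since $d-2s<\alpha$, this proves (2.1).

*Proof of Lemma 5.* Part (c) is Lemma 8(b) with $B=C$.

For (a), the directions that occur in $L_t$ and $\Gamma_t$ lie in $\mathcal H_t$. So we may differentiate the representations. For $\phi\in\mathcal H_{2t}$,
$$L_tF(\phi)=\sum_{i<i'}\mathbb E\Big[W\dot C_t(y_i-y_{i'})\int\prod_{l\ne i,i'}\phi(x+y_l)\,dx\Big],$$
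and Lemma 8(a) gives the first claim. With an independent representation $(W',y')$ of $F'$,
$$\Gamma_t(F,F')(\phi)=\frac12\sum_{i,i'}\mathbb E\Big[WW'\iint\dot C_t(z)\prod_{l\ne i}\phi(x+y_l)\prod_{l\ne i'}\phi(x+y_i-y'_{i'}+y'_l-z)\,dz\,dx\Big].$$
Represent the integral over $z$ by Lemma 8(b). The second claim follows from the inequality $1+t|y+y'|\le(1+t|y|)(1+t|y'|)$.

For (b), draw $(W,y_1,\dots,y_n)$ representing $F$, and let $\bar y=\max_i|y_i|$. Then $F(1)=\mathbb EW$ and $|W|(t'\bar y)^2\le B(t'/t)^2$. Take representatives $y_i\in[-\frac12,\frac12]^d$ and put
$$\mathcal P(z)=\int\prod_i\phi(x+zy_i)\,dx,\qquad z\in[0,1].$$
We must represent $W(\mathcal P(1)-\mathcal P(0))$ for $\phi\in\mathcal H_{2t'}$.

If $t'\bar y>1$, choose one of the two terms at random. The resulting weight satisfies
$$2|W|(1+t'\bar y)^2\le8|W|(t'\bar y)^2\le8B(t'/t)^2 .$$

If $t'\bar y\le1$, note that $\mathcal P'(0)=\sum_i\int\phi^{n-1}\,y_i\cdot\nabla\phi=0$. Hence
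$$\mathcal P(1)-\mathcal P(0)=\int_0^1(1-z)\,\mathcal P''(z)\,dz .$$
The function $\mathcal P''$ is a sum of $n^2$ terms, each containing two derivatives of the form $y_i\cdot\nabla$. On $\mathcal H_{2t'}$ such a derivative has symbol $2\pi\sqrt{-1}\,(y_i\cdot\xi)\,\chi(\xi/(4t'))$. Lemma 8(b) represents it at scale $t'$ with bound $Ct'\bar y$. Choosing $z$ and the term at random gives a representation with bound $C|W|(t'\bar y)^2\le CB(t'/t)^2$. ∎

## Appendix B. The Counterterm for $\Phi^4_3$

Let $d=3$, $s=1$, $p=4$ and $\alpha=1.1$. Then $b=0.775$, $\eta=0.45$ and $\beta_{k,2}=1.55-0.45k$, so $k_2=3$.

The parameter $r=r_2$ first enters in $V^{3,2}$. When $r=0$, induction shows that $V^{k,n}$ is homogeneous of degree $(2k+n)/4$ in $\lambda$, and vanishes unless this number is an integer. In particular $V^{2,2}=0$. Put
$$V^{[1]}=V^{0,4}+V^{1,2},\qquad V^{[2]}=V^{1,6}+V^{2,4}+V^{3,2}.$$
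Up to constants,
$$\dot V^{[1]}+LV^{[1]}=0,\qquad \dot V^{[2]}+LV^{[2]}=\Gamma(V^{[1]},V^{[1]}).$$

Since $C_1\equiv1$, formula (3.2) gives
$$V_t^{[1]}(\phi)=\lambda\int\phi^4-6\lambda G_t(0)\int\phi^2 .$$
Thus $V_N^{[1]}$ is, up to a constant, $\lambda$ times the integrated fourth Wick power relative to $G_N$, which is the covariance of $X_N-X_1$. Write $V_N^{[2]}=a\int\phi^2$. By Itô's formula,
$$V_1^{[2]}(\phi)=a\int\phi^2-\tfrac12\operatorname{Var}V_N^{[1]}(\phi+X_N-X_1)+\text{const}.$$
For a constant field $\phi=z$, orthogonality of Wick powers shows that the variance equals
$$\lambda^2\sum_{i=1}^4\binom4i^2i!\,z^{8-2i}\int G_N^i .$$
The coefficient of $z^2$ in $V_1^{[2]}(z)$ is $r$, by (3.2). Hence $a=r+48\lambda^2\int G_N^3$, which proves (1.3).

The proof of Theorem 3 is unchanged if $r$ is replaced by a sequence $r_N\to r$. Since $\int C_N^2$ converges, the theorem also covers the customary form $a_{2,N}=r'-6\lambda C_N(0)+48\lambda^2\int C_N^3$, for every $r'\in\mathbb R$.
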